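# Genus two curves with complex multiplication and good reduction outside finitely many primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a finite set of primes. We prove that only finitely many genus two curves over $\overline{\mathbb Q}$ have a simple Jacobian with complex multiplication and potentially good reduction outside $S$. The CM field and the order are arbitrary, and the proof is effective. For simple Jacobians, this proves a conjecture of Habegger and Pazuki and answers their further questions in genus two.

## 1. Introduction

A *CM curve* will mean a genus two curve $C/\overline{\mathbb Q}$ whose Jacobian $A$ is simple and has complex multiplication. Thus $\mathcal O=\operatorname{End}(A)$ is an order in a quartic CM field $K$. Let $F$ be the real quadratic subfield of $K$, and put $\Delta=|\operatorname{disc}\mathcal O|$. The surface $A$ has potentially good reduction everywhere, but $C$ need not.

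**Previous results.** Habegger and Pazuki [HP, Theorem 1.1] proved that only finitely many CM curves have potentially good reduction everywhere, provided that $F$ is fixed, $K/\mathbb Q$ is cyclic and $\mathcal O$ is maximal. They conjectured the same for all orders containing $O_F$. They also asked whether $F$ may vary, and whether bad reduction may be allowed at a finite set of primes.

Mocz [Mo] studied Faltings heights for non-maximal orders with this problem in view. Her results concern the height, not the local estimates needed below. Goren–Lauter [GL] and Yang [Ya] bound or compute the primes of bad reduction for a given field. The analogue in dimension one is the finiteness of singular moduli that are units [Hab, BHK] or $S$-units [HMR].

**New results.**

**Theorem 1.** *Let $S$ be a finite set of primes. If a CM curve has potentially good reduction at every finite place not above $S$, then $\Delta$ is bounded by an effectively computable function of $S$. In particular, there are only finitely many such curves up to isomorphism.*

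This removes all three restrictions in [HP] and allows any $S$. Curves with non-simple Jacobian are not treated in this paper.

Theorem 1 follows from an asymptotic formula. Let $\chi_{10}$ be Igusa's cusp form of weight 10, normalized to have coprime integral Fourier coefficients [Ig]. On the moduli stack of principally polarized abelian surfaces over $\mathbb Z$, its divisor is twice the locus of products of elliptic curves. Evaluate it on the abelian scheme extending $A$, and put
$$\delta_p(C)=\operatorname{Av}\bigl(-\log\|\chi_{10}(A)\|_p\bigr)\ge0,$$
where $\operatorname{Av}$ is the average over Galois conjugates. The stable reduction of $C$ is singular exactly when $A$ reduces to a polarized product. So $\delta_p(C)=0$ if and only if $C$ has potentially good reduction at all places above $p$.

**Theorem 2.** *Let $h(A)$ be the stable Faltings height. As $\Delta\to\infty$, we have $h(A)\gg\log\Delta$ and*
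$$\sum_p\delta_p(C)=(10+o(1))\,h(A),\qquad \delta_p(C)=o(h(A))\quad\text{for each fixed }p.$$
*All these estimates are effective.*

**Method.** The proof in [HP] uses equidistribution on a fixed Hilbert modular surface. We use instead the idea of Bilu, Habegger and Kühne [BHK], which has two parts.

1. Replace equidistribution by an upper bound for the number of conjugates near the divisor, obtained by counting solutions of quadratic congruences. A loss of $\Delta^{o(1)}$ is harmless, because the singularity is logarithmic.
2. The count deteriorates when the class number is small, but then the height is correspondingly large.

Section 3 gives the height bound. Sections 4 and 5 carry out the count at real and $p$-adic places together. The singularity at the cusp is worse than logarithmic, and Section 6 treats it with a sieve.

## 2. Notation and standard facts

We assume that $\Delta$ is large. Put $h=h(A)$ and $\ell=\log\Delta$, and let $\chi$ be the quadratic character of $K/F$. We write $\Pr$ for a proportion of conjugates, and $a\lesssim b$ for $a\le\Delta^{o(1)}b$.

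In an estimate at one prime $p$, the sign $\lesssim$ hides a factor $(2+\operatorname{ord}_pG)^{O(1)}$, where $G$ is a specified nonzero integer of size $\Delta^{O(1)}$. The product of these factors over $p\mid G$ is $\lesssim1$. So is the number of integers up to $\Delta^{O(1)}$ composed of primes dividing $G$.

### 2.1. Galois orbits

The Galois group of $\mathbb Q$ permutes the four CM types of $K$ transitively. Let $\Phi$ be the type of $A$ and $E\subset\overline{\mathbb Q}$ its reflex field. Then $E$ is a quartic CM field, with real subfield $E^+$. Neither $K$ nor $E$ has an imaginary quadratic subfield.

Let $U_K$ and $U_E$ be the norm one tori of $K/F$ and $E/E^+$. Define tori over $\mathbb Q$ by
$$\widetilde T=\{t\in K^\times:t\bar t\in\mathbb G_m\},\qquad T=\widetilde T/\mathbb G_m.$$
A type $\Psi=\{\phi,\phi'\}$ gives a character $[\Psi](t)=\phi(t)\phi'(t)/t\bar t$ of $T$. These four characters generate the character group, and $[\Phi]$ identifies $T$ with $U_E$. Since $U_K\to T$ is an isogeny, $L(s,\chi)$ is also the $L$-function of $E/E^+$.

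Let $H=H_1(A(\mathbb C),\mathbb Z)$, with Riemann form $\psi$. For $t\in\widetilde T(\mathbb A_f)$, let $tA$ be the surface with period lattice $tH$, principally polarized by a rational multiple of $\psi$.

Let $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/E)$ have Artin symbol $s$, and let $N_\Phi$ be the reflex norm. The main theorem of complex multiplication gives a $K$-linear quasi-isogeny $\varphi:A\to\sigma A$, respecting polarizations up to a scalar, such that
$$\varphi\circ N_\Phi(s)=\sigma\quad\text{on the adelic Tate module.}\tag{1}$$
Thus $\sigma A\cong N_\Phi(s)A$. Moreover $[\Phi](N_\Phi s)=s/\bar s$. By Hilbert's Theorem 90, averaging over the conjugates over $E$ is the same as averaging over $tA$ for $t\in T(\mathbb Q)\backslash T(\mathbb A_f)$. In Sections 4–6 it suffices to bound such averages.

### 2.2. The mass formula

Let $k/k^+$ be $K/F$ or $E/E^+$, and let $\nu:W\to k^+$ be a nondegenerate Hermitian form on a $k$-line. Let $M\subset W$ and $\mathfrak n\subset k^+$ be $\mathbb Z$-lattices, and suppose that $\nu(y_0+M)\subset\nu_0+\mathfrak n$ with $\nu_0\ne0$. Put
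$$\sigma_p=\lim_{j\to\infty}p^{2j}\operatorname{vol}\{y\in y_0+M_p:\nu(y)\equiv\nu_0\bmod p^j\mathfrak n_p\},\qquad \operatorname{vol}M_p=1.$$
Averaging over $t\in U_k(\mathbb Q)\backslash U_k(\mathbb A_f)$, we have
$$\operatorname{Av}\#\{y\in t(y_0+M):\nu(y)=\nu_0\}\ll\frac{\operatorname{covol}\mathfrak n}{\operatorname{covol}M}\cdot\frac1{L(1,\chi)}\prod_pL_p(1,\chi)\sigma_p.\tag{2}$$
The covolumes are taken in coordinates where $\nu=(\pm|z_1|^2,\pm|z_2|^2)$. This is Siegel's mass formula [We]: the solutions form a $U_k$-torsor, the left side unfolds into local volumes, and $U_k$ has Tamagawa number 2.

Suppose that $p$ is odd and unramified in $k$, that $M_p$ is an $O_{k,p}$-module containing $y_0$, and that $\mathfrak n_p$ is the ideal generated by $\nu(M_p)$. Then
$$L_p(1,\chi)\sigma_p=\sum_{\mathfrak e\mid\nu_0\mathfrak n_p^{-1}}\chi_{k/k^+}(\mathfrak e).\tag{3}$$

We use Hensel's lemma in the following form. For a polynomial map $\mathbb Z_p^4\to\mathbb Z_p^2$, call the largest absolute value of a $2\times2$ minor of its derivative the *Jacobian*. The push-forward of Haar measure from the set where the Jacobian is at least $p^{-e}$ has a density that is periodic modulo $p^{2e+1}$.

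## 3. The height

**Proposition 3.** *We have*
$$h\gg\ell,\qquad \frac{L(1+1/\ell,\chi)}{L(1,\chi)}\ll\frac h\ell,\qquad \frac1{L(1,\chi)}\ll h\ell.$$

*Proof.* **Maximal orders.** Let $L^*(s)$ be the completed $L$-function of $\chi$. Its conductor is $D_K/D_F\ge D_K^{1/2}$, where $D_K,D_F$ are the field discriminants. The height of a surface with CM by $O_K$ depends only on its type. The four types are conjugate, so they have a common height $h_0$. The averaged Colmez formula [AGHM; YZ, Theorem 1.1] and the functional equation give
$$h_0=\tfrac12(L^{*\prime}/L^*)(1)+O(1).$$
As in [Co], pair each zero $\varrho$ with $1-\bar\varrho$ in the Hadamard product. This gives
$$2\frac{L^{*\prime}}{L^*}(1)\ge\sum_\varrho\frac1{1+(\operatorname{Im}\varrho)^2}\ge\frac12\frac{L^{*\prime}}{L^*}(2).$$
Hence $h_0\ge c\log D_K-O(1)$ with an absolute $c>0$.

**Arbitrary orders.** Let $I=[O_K:\mathcal O]$, and let $A_0$ have period lattice $O_KH$. For $p\mid I$, identify the Tate modules of $A$ and $A_0$ with lattices $\mathfrak a\subset\mathfrak a_0=O_{K,p}$.

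For a lattice $\mathfrak b\subset K_p$ and a set $\Psi$ of embeddings $K\to\overline{\mathbb Q}_p$, put
$$\|\mathfrak b\|_\Psi=\max_{b_i\in\mathfrak b}\bigl|\det(\phi(b_i))_{\phi\in\Psi,\ i\le|\Psi|}\bigr|_p.$$
Omit the subscript when $\Psi$ consists of all four embeddings. Define
$$\gamma_p(\mathfrak b)=\frac14\sum_{\Psi\text{ a CM type}}\log\|\mathfrak b\|_\Psi-\frac12\log\|\mathfrak b\|.$$

The functorial Hodge–Tate map $T_pA\otimes O_{\mathbb C_p}\to\omega_{A^\vee}$ has cokernel killed by $p^{2/(p-1)}$ [FGL, Théorème II.1.1], and the same holds for $A_0$. Rationally it is the projection onto the eigenspaces of a CM type. The four types occur equally often among the conjugates. Faltings' isogeny formula, applied to $A_0^\vee\to A^\vee\cong A$, therefore gives
$$h=h_0+\sum_{p\mid I}\Bigl(\gamma_p(\mathfrak a)-\gamma_p(\mathfrak a_0)+O\Bigl(\frac{\log p}p\Bigr)\Bigr).\tag{4}$$
The errors add up to $O(\log\ell)$. We bound the main terms in two ways.

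First, $\gamma_p$ is invariant under $K_p^\times$. Since $\|\mathfrak b\|_\Psi$ is the volume of the $\overline{\mathbb Z}_p$-span of a projection of $\mathfrak b$, we have
$$\gamma_p(\mathfrak b+\mathfrak b')+\gamma_p(\mathfrak b\cap\mathfrak b')\le\gamma_p(\mathfrak b)+\gamma_p(\mathfrak b').$$
There are finitely many $\mathcal O_p$-lattices modulo $K_p^\times$. Those that minimize $\gamma_p$ are closed under sums and under $K_p^\times$, so one of them is an $O_{K,p}$-module. Thus $\gamma_p(\mathfrak a)\ge\gamma_p(\mathfrak a_0)$.

Second, the projector attached to a type $\Psi$ has operator norm at most $\|\mathfrak a\|_\Psi\|\mathfrak a\|_{\bar\Psi}/\|\mathfrak a\|$ with respect to $\mathfrak a\otimes\overline{\mathbb Z}_p$. Each primitive idempotent of $K\otimes\overline{\mathbb Q}_p$ is a product of two such projectors, one from each pair $\{\Psi,\bar\Psi\}$. So every element of $O_K$ has operator norm at most $\exp(4\gamma_p(\mathfrak a))$. As $O_K/\mathcal O$ is generated by three elements, $\gamma_p(\mathfrak a)\ge-\frac1{12}\log|I|_p$. Also $\gamma_p(\mathfrak a_0)\le-\frac14\log|D_K|_p$.

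Now (4) yields
$$h\ge h_0+\max\bigl\{0,\tfrac1{12}\log I-\tfrac14\log D_K\bigr\}-O(\log\ell).$$
Since $\Delta=I^2D_K$, we get $h\gg\ell$ and $h_0\ll h$.

**The $L$-value.** The classical zero-free region [IK, Chapter 5] gives $(L'/L)(s,\chi)=1/(s-\beta)+O(\ell)$ for $1\le s\le2$. The first term is present only if there is an exceptional real zero $\beta$. In that case $1/(1-\beta)=2h_0+O(\ell)\ll h$. Integrating from $1$ to $1+1/\ell$ proves the second assertion. The third follows from $L(1+1/\ell,\chi)\gg\ell^{-2}$. ∎

## 4. The counting theorem

Let $\mathcal B\supset K$ be a central simple $\mathbb Q$-algebra of degree four, with a symplectic involution $\dagger$ inducing complex conjugation on $K$. Let $\mathcal M\supset\mathcal O$ be a $\dagger$-stable order. The space
$$V=\{\lambda\in\mathcal B:\lambda^\dagger=\lambda,\ \operatorname{trd}\lambda=0\}$$
has dimension five and carries the quadratic form $(\lambda,\lambda)=\lambda^2\in\mathbb Q$. It contains the integral lattice
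$$\Lambda=\{2a-\tfrac12\operatorname{trd}a: a\in\mathcal M,\ a^\dagger=a\}.$$

The torus $T$ acts on $V$ by conjugation. Its weights are the trivial character and the four $[\Psi]$. Hence $V=\mathbb Qv\perp W$, where $v\in F$ is primitive in $\Lambda$ and $W$ is an $E$-line on which $T=U_E$ acts by multiplication. On $W$ we have $(y,y)=\operatorname{Tr}\nu(y)$ for a Hermitian form $\nu$. In this section $\operatorname{Tr}$ and $N$ refer to $E^+/\mathbb Q$.

Write $\nu(\lambda)$ for the value of $\nu$ on the $W$-component of $\lambda$. In terms of weight components,
$$\nu(\lambda)=(\lambda_\Phi+\lambda_{\bar\Phi})^2=\lambda_\Phi\lambda_{\bar\Phi}+\lambda_{\bar\Phi}\lambda_\Phi.\tag{5}$$

Fix a place $w$ of $E^+$ and $0<\epsilon<1$. Call $\lambda\in V$ *$\epsilon$-close* if $\lambda^2=1$, both real conjugates of $\nu(\lambda)$ lie in $[-2,2]$, and $|\nu(\lambda)|_w\le\epsilon$.

**Theorem 4.** *There is an absolute $\kappa>0$ such that*
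$$\Pr(t\Lambda\text{ contains an }\epsilon\text{-close vector})\lesssim\frac{\epsilon^\kappa}{L(1,\chi)}.$$

Throughout this section, implied constants may depend on $\det\Lambda$ and on the prime below $w$.

### 4.1. The invariants

We count vectors according to their invariants $x=(\lambda,v)$ and $\nu=\nu(\lambda)$. For maximal orders, these also index the intersection formula of [Ya].

Put $D=v^2$ and $X=\sqrt D$. The positive integer $D$ is not a square. Write $(\Lambda,v)=e\mathbb Z$, so that $e\mid\det\Lambda$. The lattice $M=\Lambda\cap W$ satisfies
$$[M^\vee:M]=D|\det\Lambda|/e^2\asymp D.$$
Let $R$ be the multiplier ring of $M$ in $E^+$. It is also the multiplier ring of $M^\vee$. Write $R=\mathbb Z+fO_{E^+}=\mathbb Z[\theta]$ with $\theta\in fO_{E^+}$. Embed $E^+$ in $\mathbb R$, using $w$ if $w$ is real, and put $Y=\sqrt{\operatorname{disc}R}\in E^+$.

We have $X,Y,D_E\le\Delta^{O(1)}$. Indeed, $\mathcal O$ has a basis of size $\Delta^{O(1)}$, which bounds $D$. The commutator with a small nonzero imaginary element of $\mathcal O$ preserves $M$, and acts on it as an imaginary element of $E$. This element generates $E$, and its square lies in $R\setminus\mathbb Z$.

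For $x\in e\mathbb Z$, the $W$-components of the vectors $\lambda\in\Lambda$ with $(\lambda,v)=x$ form a coset $y_x+M\subset M^\vee$. Put
$$d=\gcd(x,D),\qquad m=D-x^2\ne0.$$
Since $v$ is primitive, $y_x$ has order $D/d$ modulo $M$. The invariants of an $\epsilon$-close vector of $t\Lambda$ satisfy
$$\nu\in\nu(y_x)+R^\vee,\qquad\operatorname{Tr}\nu=m/D,\qquad\text{both conjugates of }\nu\text{ lie in }[-2,2],\tag{6}$$
where $R^\vee$ is the trace dual. It follows that $|x|\le3X$ and that $DY^2\nu$ is a nonzero algebraic integer.

For fixed $x$, we parametrize $\nu$ by the integer $n=\operatorname{Tr}(\theta\nu)-(\theta y_x,y_x)$. Increasing $n$ by one changes $\nu$ by $\pm1/Y$.

### 4.2. Local densities

Let $(x,\nu)$ satisfy (6). Let $\sigma_p$ be the density of $\nu$ on $y_x+M$, with $\mathfrak n=R^\vee$. Put $G=2\det\Lambda\cdot DY^2D_E\,N(DY^2\nu)$. For $p\nmid G$, the lattice $M_p$ is a unimodular binary $O_{E^+,p}$-lattice, hence an $O_{E,p}$-module. So (3) gives $L_p(1,\chi)\sigma_p=1$.

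**Lemma 5.** *For each $x$ and $p$ there is $n^*\in\mathbb Z_p$, independent of $n$, such that*
$$\sigma_p\lesssim|d|_p^{-1/2}|f|_p^{-1}\qquad\text{and}\qquad\sigma_p\lesssim|m|_p^{-1/2}g^{1/2}.$$
*Here $g$ is the largest power of $p$ dividing both $4n-n^*$ and $f$.*

*Proof.* We work over $\mathbb Z_p$ and omit the subscripts $p$. Let $\mathbf e$ be the standard additive character. For $\alpha\in R$ put
$$P_\alpha(y)=(\alpha y,y)-\operatorname{Tr}(\alpha\nu),\qquad J_k(\alpha)=\int_{y_x+M}\mathbf e(P_\alpha(y)/p^k)\,dy.$$
The Gram determinant of $y,\theta y$ is $Y^2N\nu(y)$. So near the fibre the Jacobian is at least $|G|^{O(1)}$. By Hensel's lemma and orthogonality of characters,
$$\sigma=1+\sum_{k=1}^{k_0}p^{2k}\int_{R\setminus pR}J_k(\alpha)\,d\alpha,\qquad k_0\ll1+\operatorname{ord}_pG.$$
Fix $k$.

*Step 1: the Gauss sum.* Translate $y$ by those $u\in M$ with $\alpha u\in p^kM^\vee$. This shows that $J_k(\alpha)=0$ unless $2\alpha y_x\in\alpha M+p^kM^\vee$. Equivalently, there must be a vector
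$$y_\alpha\in y_x+\tfrac12M\quad\text{with}\quad2\alpha y_\alpha\in p^kM^\vee.$$
Put $\iota(\alpha)=[M^\vee:\alpha M^\vee+p^kM^\vee]$. When $y_\alpha$ exists, squaring the Gauss sum gives
$$p^{4k}|J_k(\alpha)|^2\ll[M^\vee:\alpha M+p^kM^\vee]\le\iota(\alpha)\,[M^\vee:M+2\mathbb Z_py_x]\ll\iota(\alpha)|d|^{-1}.$$

Put $c_\alpha=P_\alpha(y_\alpha)$. For $s\in\mathbb Z_p^\times$, dilation by $s$ about $y_\alpha$ gives
$$J_k(s^2\alpha)=\mathbf e\bigl((s^2-1)c_\alpha/p^k\bigr)J_k(\alpha).$$
Averaging over $s$ gains a factor $O(\gamma(\alpha))$, where $\gamma(\alpha)=\min\{1,|c_\alpha/p^k|^{-1/2}\}$. Set $\gamma(\alpha)=0$ if $y_\alpha$ does not exist. The $k$-th term of the sum is then
$$\ll|d|^{-1/2}\int_{R\setminus pR}\iota^{1/2}\gamma\,d\alpha.\tag{7}$$

*Step 2: the mean square of $\gamma$.* Since $2(D/d)y_\alpha\in M$, we have
$$4(D/d)c_\alpha\equiv-4(D/d)\operatorname{Tr}(\alpha\nu)\pmod{p^k}.$$
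Adding $a\in\mathbb Z_p$ to $\alpha$ changes the right side by $-4am/d$. Integrating first over $a$ gives
$$\int\gamma^2\,d\alpha\lesssim p^{-k}|m/d|^{-1}.\tag{8}$$

*Step 3: the size of $\iota$.* Let $\alpha\in R\setminus pR$. Neither $\alpha$ nor its conjugate is divisible by $p$ as an endomorphism of $M^\vee$. So the smallest elementary divisor of $\alpha$ is $1$, the largest is $|N\alpha|^{-1}$, and the product of all four is $|N\alpha|^{-2}$. Therefore
$$\iota(\alpha)\le\min\{|N\alpha|^{-2},\ p^k|N\alpha|^{-1},\ p^{3k}\}.$$

Partition $R\setminus pR$ into sets $B_i$, where $i$ is the largest integer $\le k$ with $\alpha\in p^iO_{E^+}$. If $i\ge1$ and $\alpha\in B_i$, then $p^i\mid f$, and $\alpha=b(\theta+a)$ with $b\in\mathbb Z_p^\times$ and $a\in p^i\mathbb Z_p$. In particular $\operatorname{vol}B_i\le p^{-i}$.

For $i<k$, the part of $B_i$ where $\operatorname{ord}_pN\alpha\ge2i+j$ has volume $\ll p^{-i-j}$. Indeed, $\alpha/p^i$ lies in the order $\mathbb Z_p+p^{-i}fO_{E^+}$ but not in $pO_{E^+}$. It is a unit unless that order is maximal, and for a maximal order the estimate is immediate. Summing over $j$, and using $\iota\le p^{3k}$ when $i=k$, we obtain
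$$\int_{B_i}\iota\lesssim p^{k+i},\qquad\int_{B_i}\iota^{1/2}\lesssim\min\{p^i,p^{k/2}\}.\tag{9}$$
Together with (7), this proves the first bound of the lemma.

*Step 4: dependence on $n$.* Choose $y^*\in y_x+\frac12M$ with $2\theta y^*\in p^{i^*}M^\vee$, where $i^*\le\operatorname{ord}_pf$ is as large as possible. Put $n^*=4(\theta y^*,y^*)-4(\theta y_x,y_x)$.

Suppose that $\alpha=b(\theta+a)\in B_i$ with $i\ge1$, and that $y_\alpha$ exists. Then $2\theta y_\alpha\in p^iM^\vee$, so $i\le i^*$. Moreover
$$4(\theta y_\alpha,y_\alpha)-4(\theta y^*,y^*)=\bigl(2\theta(y_\alpha+y^*),\,2(y_\alpha-y^*)\bigr)\in p^i\mathbb Z_p.$$
As $4P_1(y_\alpha)\in\mathbb Z_p$, it follows that $4c_\alpha\equiv b(n^*-4n)\pmod{p^i}$.

If $p^i>g$, we conclude that $\gamma\le(g/p^k)^{1/2}$ on $B_i$. Then (9) gives $\int_{B_i}\iota^{1/2}\gamma\lesssim g^{1/2}$. If $p^i\le g$, Cauchy–Schwarz with (8) and (9) bounds the same integral by $\lesssim g^{1/2}|m/d|^{-1/2}$. Now (7) gives the second bound. ∎

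Let $m_*$ be the largest divisor of $m$ composed of primes dividing $Df$. At primes not dividing $Df$, use the first bound of the lemma. By (2), the average number of $\lambda\in t\Lambda$ with invariants $(x,\nu)$ is
$$\lesssim\frac1{XY\,L(1,\chi)}\min\Bigl\{m_*^{1/2}\gcd(4n-n^*,f)^{1/2},\ d^{1/2}f\Bigr\},\tag{10}$$
where the integer $n^*$ depends only on $x$.

### 4.3. Proof of Theorem 4

Since $L(1,\chi)\lesssim1$, we may assume that $\epsilon$ is small. Call $(x,\nu)$ *admissible* if it satisfies (6) and $|\nu|_w\le\epsilon$. Let $\kappa_1>0$ be a small absolute constant.

**Case 1: $Y\ge\epsilon^{-\kappa_1}$.** Fix $x$. If $w$ is real, the admissible $n$ lie in an interval of length $2\epsilon Y$. If $w\mid p$, they lie in an interval of length $4Y$, and in one class modulo a power of $p$ that is at least $1/\epsilon$. In both cases
$$\sum_n\gcd(4n-n^*,f)^{1/2}\ll\sum_{a\mid f}a^{1/2}\bigl(1+Y\min\{\epsilon,1/a\}\bigr)\lesssim Y^{1/2}+Y\epsilon^{1/2}.$$

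By [BHK, Lemma 2.4], the solutions of $x^2\equiv D\pmod a$ lie in at most $2^{\omega(a)+1}$ classes to a modulus that is at least $\sqrt a$. There are $\lesssim1$ possible values $a\ll D$ of $m_*$. Hence $\sum_{|x|\le3X}m_*^{1/2}\lesssim X$.

The sum of (10) over admissible pairs is therefore $\lesssim(\epsilon^{1/2}+Y^{-1/2})/L(1,\chi)$, as required.

**Case 2: $Y<\epsilon^{-\kappa_1}$.** If an admissible pair exists, Liouville's inequality for $DY^2\nu$ gives $\epsilon\gg(XY)^{-4}$. Thus $X\ge\epsilon^{-1/5}$. If $x=0$, then $Y^2\nu$ is already integral, so $\epsilon\gg Y^{-4}$. This is impossible, so $x\ne0$.

Let $\vartheta X$ be the number of $x$ that occur in admissible pairs. We claim that
$$\vartheta\ll(Y\epsilon^{1/10})^c\quad\text{for an absolute }c>0.\tag{11}$$
The theorem follows from this claim. Each $x$ has $O(Y)$ values of $\nu$, and $\sum_{0<|x|\le3X}\gcd(x,D)\lesssim X$. By Cauchy–Schwarz, the sum of (10) is $\lesssim Y\vartheta^{1/2}/L(1,\chi)$. This suffices if $\kappa_1$ is small.

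To prove (11), choose $\nu_1\in\nu(y_e)+R^\vee$ of trace $-e^2/D$, and $\nu_0\in R^\vee$ of trace $1$. Put $\xi=Y\nu_1$. For $x=ej$ we have
$$Y\nu=j^2\xi+Y\nu_0+n_j,\qquad n_j\in\mathbb Z.\tag{12}$$
Let $\|\cdot\|$ denote distance to $\mathbb Z$. We first show that
$$\|q\xi\|\gg1/(qXY)\qquad\text{for all integers }q\ge1.\tag{13}$$
If $\alpha\in R$ and $\alpha y_e\in M$, then $\alpha\nu_1\in R^\vee$. So the $R$-module $R\nu_1+R^\vee$ contains $R^\vee$ with index $\ll D$. Its nonzero elements therefore have norm $\gg1/(DY^2)$ in absolute value. It contains an element of absolute value $\|q\xi\|/Y$ and trace $-qe^2/D$. Hence $\|q\xi\|(\|q\xi\|+qYe^2/D)\gg1/D$, which gives (13).

We use Weyl's inequality in its standard inverse form [GT, §4]. If $\|\alpha j^2+\beta\|\le\vartheta/100$ for at least $\vartheta X$ integers $|j|\le3X$, then some $1\le q\ll\vartheta^{-O(1)}$ satisfies $\|q\alpha\|\ll\vartheta^{-O(1)}X^{-2}$.

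If $w$ is real, apply this to (12) with $\alpha=\xi$. By (13), either $\vartheta\ll\epsilon Y$ or $\vartheta^{O(1)}\ll Y/X$. Both imply (11).

Suppose that $w\mid p$. Choose $p^k\asymp\epsilon^{-1/10}$, and fix an admissible $j_0$. For every admissible $j$, the number
$$(j^2-j_0^2)\xi+n_j-n_{j_0}$$
is divisible by $p^k$ at $w$ and is $O(Y)$ in $\mathbb R$. Let $p^i$ be the largest power of $p$ dividing all the $j^2-j_0^2$. Then $\vartheta X\ll Xp^{-i/2}+1$, so we may assume that $p^i\ll\vartheta^{-2}$.

A value of $j$ attaining $p^i$ shows that $p^i\xi\equiv a\pmod{p^k}$ at $w$ for some integer $a$. Consequently $n_j-n_{j_0}\equiv-a(j^2-j_0^2)/p^i\pmod{p^k}$ for every admissible $j$. The real estimate now reads
$$\|(j^2-j_0^2)\alpha\|\ll Yp^{-k},\qquad\alpha=p^{-k}(\xi-ap^{-i}).$$
Note that $\|qp^i\xi\|\le p^{k+i}\|q\alpha\|$. By Weyl's inequality and (13), either $\vartheta\ll Yp^{-k}$ or $\vartheta^{O(1)}\ll p^kY/X$. Both imply (11). ∎

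## 5. Distance to the product locus

Let $\operatorname{prox}_w(t)$ be the supremum of $\log(1/\epsilon)$ over those $\epsilon$ for which $t\Lambda$ contains an $\epsilon$-close vector. Set it equal to $0$ if there are none. Theorem 4 and Proposition 3 give
$$\operatorname{Av}\operatorname{prox}_w\le\int_0^\infty\min\{1,\Delta^{o(1)}he^{-\kappa s}\}\,ds\le o(\ell)+O(\log h)=o(h).\tag{14}$$

### 5.1. The infinite place

**Proposition 6.** *If $\tau$ denotes a Siegel reduced period matrix, then $\operatorname{Av}\log^+(1/|\tau_{12}|)=o(h)$.*

*Proof.* Take $\mathcal M=\operatorname{End}_{\mathbb Z}(H)$, so that $|\det\Lambda|=16$. Let $w$ be given by $E^+\subset\mathbb C$. A period matrix $\tau$ of $tA$ defines the involution
$$\lambda(a+\tau b)=\varsigma a+\tau\varsigma b\qquad(a,b\in\mathbb R^2,\ \varsigma=\operatorname{diag}(1,-1)).$$
It lies in $t\Lambda$. Its complex antilinear part is $\lambda_\Phi+\lambda_{\bar\Phi}$, and is given by
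$$z\mapsto i\tau_{12}\begin{pmatrix}0&-1\\1&0\end{pmatrix}(\operatorname{Im}\tau)^{-1}\bar z.$$
By (5), $\nu(\lambda)=-|\tau_{12}|^2/\det\operatorname{Im}\tau$. For reduced $\tau$ this gives $|\nu(\lambda)|\le2|\tau_{12}|^2$.

The quadratic form is positive on the complex linear part of $V_{\mathbb R}$. So the other conjugate of $\nu(\lambda)$ lies in $[0,1+|\nu(\lambda)|]$. Thus $\lambda$ is $2|\tau_{12}|^2$-close whenever $2|\tau_{12}|^2<1$. Apply (14). ∎

### 5.2. Finite places

**Proposition 7.** *For each fixed $p$, we have $\delta_p(C)=o(h)$.*

*Proof.* Embed $\overline{\mathbb Q}$ in $\overline{\mathbb Q}_p$, and let $w$ denote the resulting places of $E$ and $E^+$. We may assume that some conjugate over $E$ reduces to a polarized product, and we call that conjugate $A$.

As in [GL], both factors are supersingular. Otherwise $K$ could not embed in the endomorphism algebra of the product, since $K$ has no imaginary quadratic subfield. Take $\mathcal M$ to be the endomorphism ring of the reduction, with its Rosati involution. Then $\Lambda$ is positive definite, of determinant $16p^2$.

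For rational $r>0$, let $\mathcal M_r(tA)\subset\mathcal B$ be the order of endomorphisms of $tA$ over $\overline{\mathbb Z}_p/p^r$. At each prime, $t$ gives a Galois equivariant isomorphism between the Tate modules of $A$ and $tA$. It therefore gives an isomorphism between their divisible groups, by Tate's theorem in the case of $p$. Integrality of an endomorphism can be checked on these groups. Hence
$$\mathcal M_r(tA)\otimes\widehat{\mathbb Z}=t\bigl(\mathcal M_r(A)\otimes\widehat{\mathbb Z}\bigr)t^{-1}.\tag{15}$$
The same holds for the special fibre, so the lattice attached to $tA$ is $t\Lambda$.

Let $s\in O_{E_w}^\times$, and let $\sigma$ be an element of inertia with Artin symbol $s$. Then $\sigma$ identifies the special fibres of $A$ and $\sigma A$, and carries $\mathcal M_r(A)$ onto $\mathcal M_r(\sigma A)$. The quasi-isogeny in (1) reduces to this same identification, as one sees on prime-to-$p$ Tate modules. By (15), $N_\Phi(s)$ normalizes $\mathcal M_r(A)\otimes\mathbb Z_p$. Since $\widetilde T$ is commutative, it also normalizes $\mathcal M_r(tA)\otimes\mathbb Z_p$.

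Consider the five weights of $V$ as characters of $s$. The weights $[\Phi]$ and $[\bar\Phi]$ have degrees $1$ and $-1$ in the given embedding of $E_w$, and the other three have degree $0$. So we can choose $s$ such that each of these two eigenvalues differs from the other four. There are finitely many possibilities for $E\otimes\mathbb Q_p$, so the differences can be taken $\gg_p1$. Lagrange interpolation gives a constant $c=c(p)$ such that
$$\lambda\in V\cap\mathcal M_r(tA)\quad\Longrightarrow\quad p^c\lambda_\Phi,\ p^c\lambda_{\bar\Phi}\in\mathcal M_r(tA)\otimes\overline{\mathbb Z}_p.\tag{16}$$

Now suppose that $\|\chi_{10}(tA)\|_p=p^{-2r}$ with $r\ge2$. Then $tA$ is a polarized product modulo $p^r$. The involution $\lambda=(1,-1)$ of this product lies in $t\Lambda\cap\mathcal M_r(tA)$.

By crystalline functoriality, $\mathcal M_r(tA)$ acts on the integral de Rham homology $H_{\rm dR}$ of $tA$. It maps the Hodge filtration $\mathrm{Fil}$ into $\mathrm{Fil}+p^rH_{\rm dR}$. Rationally, $\mathrm{Fil}$ is the sum of the eigenspaces belonging to $\Phi$ or to $\bar\Phi$. For weight reasons, one of $\lambda_\Phi,\lambda_{\bar\Phi}$ kills $\mathrm{Fil}$. Call it $\lambda_+$, and call the other $\lambda_-$. For primitive $\omega\in\mathrm{Fil}$, (5) and (16) give
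$$p^{2c}\nu(\lambda)\omega=(p^c\lambda_+)(p^c\lambda_-)\omega\in p^rH_{\rm dR}.$$
So $|\nu(\lambda)|_w\le p^{2c-r}$. Both real conjugates of $\nu(\lambda)$ lie in $[0,1]$, because $V$ is positive definite. Thus
$$-\log\|\chi_{10}(tA)\|_p\le2\operatorname{prox}_w(t)+O_p(1).$$
Apply (14). ∎

## 6. The cusp

Let $\rho(A)$ be the maximum of $\|\omega\|^{-2}$ over nonzero periods $\omega$, where $\|\cdot\|$ is the Hermitian norm of the polarization.

**Proposition 8.** *We have $\operatorname{Av}\rho=o(h)$.*

The Galois orbit is a union of $U_K(\mathbb A_f)$-orbits, so it suffices to average over one of these.

Consider the plane lattice $\mathfrak t=\{\eta\in\mathcal O:\bar\eta=-\eta\}$, embedded in $(i\mathbb R)^2$ by $\Phi$. Let $\mathcal V\le\Delta^{O(1)}$ be its covolume and $\eta_1,\eta_2$ a reduced basis. Every nonzero $\eta\in\mathfrak t$ generates $K$. Comparing discriminants gives
$$|\eta|\gg\Delta^{1/12}.\tag{17}$$

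Put $q_\eta(\omega)=\psi(\eta\omega,\omega)$, and identify $\eta$ with the symmetric Gram matrix of $q_\eta$ on $H$. This matrix is divisible by $p$ only if $\eta\in p\mathfrak t$. Define $\mu:H\to\mathfrak t$ by
$$q_\xi(\omega)=\det(\mu(\omega),\xi)\quad\text{for all }\xi\in\mathfrak t,$$
with determinants taken in the basis $\eta_1,\eta_2$. The pairing $\det$ identifies $\mathfrak t$ with its dual lattice, which has covolume $1/\mathcal V$. Under this identification $\mu$ is a Hermitian form. Also $0<|\mu(\omega)|\le\mathcal V\|\omega\|^2$ for $\omega\ne0$.

Let $\sigma_p(\eta)$ be the density of the equation $\mu=\eta$. By (2) and (3),
$$\Pr(\rho\ge y)\ll\frac{(\log\ell)^2}{\mathcal V\,L(1,\chi)}\sum_{0<|\eta|\le\mathcal V/y}\Sigma(\eta)r(\eta),\tag{18}$$
where
$$\Sigma(\eta)=\prod_{p\mid2\Delta}\sigma_p(\eta),\qquad r(\eta)=\sum_{\mathfrak e\mid\mathfrak m(\eta)}\chi(\mathfrak e)\lesssim1.$$
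Here $\mathfrak m(\eta)$ is the ideal of $O_F$, prime to $2\Delta$, whose local components appear in (3). Its norm is $\Delta^{O(1)}$. For $\mathfrak e$ prime to $2\Delta$, the condition $\mathfrak e\mid\mathfrak m(\eta)$ defines a sublattice of $\mathfrak t$ of index $N\mathfrak e$.

### 6.1. Local densities

Write $\eta=b\eta_0$ with $b\ge1$ and $\eta_0$ primitive. Choose $\eta'$ with $\det(\eta_0,\eta')=1$. The fibre $\mu=\eta$ is given by $q_{\eta_0}=0$ and $q_{\eta'}=b$. Let $p^e$ be the largest power of $p$ dividing all $2\times2$ minors of $\eta_0$. Take $G=2\Delta N_{K/\mathbb Q}(\eta)$.

**Lemma 9.**

(a) *We have $\sigma_p(\eta)\lesssim|b|_p^{-1}p^{e/2}$.*

(b) *If $\sigma_p(\eta)\ne0$, then $\eta_0$ lies in one of $O(1)$ sublattices of $p$-power index at least $\max\{p^{e/2},p^e|b|_p\}$. These sublattices depend on $\eta$ only through $e$ and $|b|_p$.*

(c) *There is a form $\Gamma_p$ of degree 10 on $\mathfrak t_p$, nonzero modulo $p$, such that for every $\eta$ the Jacobian of $\mu$ on the fibre over $\eta$ is at least $|4\Gamma_p(\eta)|_p$.*

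*Proof.* Absolute values are $p$-adic. Contract the wedge of the two gradients with $\omega$. This shows that the Jacobian on the fibre is at least $|4b|\,|\eta_0\omega|$.

(a) This lower bound is at least $|4N_{K/\mathbb Q}\eta|$. So the density can be computed modulo $p^k$ with $k\ll1+\operatorname{ord}_pG$. Multiplying $\omega$ by units shows that $\gg p^k|b|$ residues of $q_{\eta'}$ occur as often as $b$ does. Hence
$$\sigma_p\ll|b|^{-1}p^k\operatorname{vol}\{q_{\eta_0}\equiv0\bmod p^k\}.$$
Expand in additive characters. The first two elementary divisors of $\eta_0$ are $1$ and $p^e$, so a normalized Gauss sum of level $p^j$ is $\ll p^{e/2-j}$. There are at most $p^j$ such sums, which proves (a).

(b) The sum of two non-proportional symmetric matrices of rank one has rank two. So some $2\times2$ minor, viewed as a quadratic form on $\mathfrak t$, is nonzero modulo $p$. The point $[\eta_0]\in\mathbb P^1$ lies within $p^{-e/2}$ of one of its roots. This proves (b) if $|b|\le p^{-e/2}$.

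Otherwise, choose a basis of $H_p$ in which $\eta_0\equiv\operatorname{diag}(u,0,0,0)\pmod{p^e}$, with $u$ a unit. On the fibre we have $|\omega_1|\le p^{-e/2}<|b|$. Hence $|\eta'_{ij}|\ge|b|$ for some $i,j\ge2$. The vector of $2\times2$ minors of $\eta_0+z\eta'$ therefore has derivative of size at least $|b|$ at $z=0$. This statement is independent of the basis. So one of the 36 minors in a fixed basis has a root within $p^{-e}/|b|$ of $[\eta_0]$, which proves (b).

(c) For each $i=1,\dots,4$, choose an $i\times i$ minor whose Gauss norm $m_i$, as a form on $\mathfrak t_p$, is largest. Let $\Gamma_p$ be their product, scaled to have Gauss norm one. We may assume that $\Gamma_p(\eta_0)\ne0$.

Use row and column operations to put $\eta_0$ in Smith form $\operatorname{diag}(c_1,\dots,c_4)$. Then $|c_1\cdots c_i|\ge m_i|\Gamma_p(\eta_0)|$. For $j>i$, the numbers
$$c_1\cdots c_{i-1}\eta'_{ij},\qquad c_1\cdots c_{i-1}\eta'_{ji},\qquad c_1\cdots c_i\sum_{l\le i}\eta'_{ll}/c_l$$
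are linear coefficients of $i\times i$ minors of $\eta_0+z\eta'$. So they have absolute value at most $m_i$. It follows that, for all $i,j$,
$$|\eta'_{ij}|\le\max\{|c_i|,|c_j|\}/|\Gamma_p(\eta_0)|.$$
Let $\omega_i$ and $\omega'_j$ be the coordinates of $\omega$ in the row and column bases. Since $\eta_0$ is symmetric, $|c_i\omega_i|$ and $|c_j\omega_j'|$ are both at most $|\eta_0\omega|$. From $b=\sum\eta'_{ij}\omega_i\omega'_j$ we get $|\eta_0\omega|\ge|b\Gamma_p(\eta_0)|$. This proves (c). ∎

For odd $p$, put $\phi_p(\eta)=\sigma_p(\eta)$ if $p\nmid\Gamma_p(\eta)$, and $\phi_p(\eta)=0$ otherwise. In the first case the fibre is a smooth surface modulo $p$, of degree at most four. So $\phi_p$ is a function on $\mathfrak t/p$ with $0\le\phi_p\le4$. Let $\phi_p^0$ be $\phi_p$ minus its mean.

**Lemma 10.** *For fixed $k$, with all variables ranging over $\mathfrak t/p$,*
$$\operatorname{Av}_{\zeta_1,\dots,\zeta_k}\Bigl|\operatorname{Av}_\eta\prod_{I\subset\{1,\dots,k\}}\phi_p^0\Bigl(\eta+\sum_{i\in I}\zeta_i\Bigr)\Bigr|\ll_kp^{-1/2}.$$

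*Proof.* For $p\nmid\Gamma_p(\eta)$, orthogonality gives $\phi_p(\eta)=1+\sum_\xi a(\xi)$. Here $\xi$ runs over $\mathbb P(\mathfrak t/p)$, and
$$a(\xi)=p^{-3}\#\{\omega\in H/p:q_\xi(\omega)=\det(\eta,\xi)\}-1.$$
If $q_\xi$ has rank $j$ and discriminant $d$, the classical formula is
$$a(\xi)=\begin{cases}p^{-(j-1)/2}\left(\dfrac{(-1)^{(j-1)/2}d\det(\eta,\xi)}p\right),&j\text{ odd},\\[2mm] p^{-j/2}\left(\dfrac{(-1)^{j/2}d}p\right)\bigl(p\,1_{\det(\eta,\xi)=0}-1\bigr),&j\text{ even}.\end{cases}$$

Let $j\ge2$ now be the generic rank of the pencil modulo $p$, and let $g$ be a nonzero principal minor of that size. Suppose also that $g(\eta)\ne0$. Each zero $\xi$ of $g$ contributes $\pm\bigl(\frac{\det(\eta,\xi)}p\bigr)$ if it has rank one, and $O(1/p)$ otherwise. For the other $\xi$ we may take $d=g(\xi)$. Their total contribution is:

- $O(1/p)$, if $j=4$;
- $O(p^{-1/2})$, if $j=3$, by Weil's bound, since $\eta$ is a simple root of $g(\xi)\det(\eta,\xi)$;
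- $O(1/p)$, if $j=2$ and $g$ has a double root;
- $\bigl(\frac{-g(\eta)}p\bigr)+O(1/p)$, if $j=2$ and $g$ has distinct roots.

So, outside $O(p)$ points, $\phi_p^0$ is $O(p^{-1/2})$ plus a bounded number of signed Legendre symbols of squarefree forms of degree one or two. For all but a proportion $O(1/p)$ of the $\zeta_i$, every resulting product of translated forms is squarefree. Weil's bound completes the proof. ∎

### 6.2. Large $y$

Let $b_*=\prod_{p\mid2\Delta}|b|_p^{-1}$ and $s=\prod_{p\mid2\Delta}p^e$. Lemma 9(a) gives $\Sigma(\eta)\lesssim b_*s^{1/2}$. We claim that, for $X\le\Delta^{O(1)}$ and $Q\ge1$,
$$\sum_{\substack{0<|\eta|\le X\\ b_*s^{1/2}\ge Q}}\Sigma(\eta)\lesssim X\Delta^{-1/36}+Q^{-1/2}X^2/\mathcal V.\tag{19}$$

Fix $b_*$, $s$ and a dyadic range $|\eta_0|\asymp X_0\ll X/b_*$. There are $\lesssim1$ such choices. By Lemma 9(b), $\eta_0$ lies in one of $\lesssim1$ lattices of index $d\ge\max\{s^{1/2},s/b_*\}$. Each contains $\ll1+X_0^2/(d\mathcal V)$ primitive vectors in the range. There are $\ll X/(X_0b_*)$ choices of $b$. The contribution is thus
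$$\lesssim\frac{Xs^{1/2}}{X_0}+\frac{X^2}{\mathcal V}\cdot\frac{s^{1/2}}{db_*}.$$
Since $s^3$ divides $N_{K/\mathbb Q}\eta_0\ne0$, we have $s^{1/2}\ll X_0^{2/3}$. Then (17) bounds the first term. For the second, $s^{1/2}/(db_*)\le\min\{b_*^{-1},s^{-1/2}\}\le Q^{-1/2}$. This proves (19).

Taking $Q=1$, and using (18) and Proposition 3, we get
$$\Pr(\rho\ge y)\lesssim h\bigl(y^{-2}+\Delta^{-1/36}y^{-1}\bigr)\qquad(y\ge1).\tag{20}$$

### 6.3. Small $y$

Put $Z=\Delta^{\kappa_0}$, where $\kappa_0>0$ is a sufficiently small absolute constant. We now remove the loss $\Delta^{o(1)}$ and show that
$$\Pr(\rho\ge y)\ll hy^{-2}\qquad(1\le y\le Z).\tag{21}$$
We combine the $q$-analogue of van der Corput's method [GR] with a sieve in the style of Shiu [Sh]. Sieve bounds for CM orbits also appear in Khayutin's work [Kh].

Enclose the disc in (18) in a box $B$, with respect to $\eta_1,\eta_2$, containing $|B|\asymp\mathcal V/y^2$ lattice points. By (17), both sides of $B$ contain at least $\Delta^{1/13}$ points.

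*Step 1: truncation.* Put
$$j(\eta)=\prod_{p\mid2\Delta,\ p\le Z}|\Gamma_p(\eta)|_p^{-1},\qquad\Sigma'(\eta)=1_{j(\eta)\le Z}\prod_{p\mid2\Delta,\ p\le Z}\sigma_p(\eta).$$
Call $\eta$ *exceptional* if $j(\eta)>Z$, or if $p\mid\Gamma_p(\eta)$ for some prime $p>Z$ dividing $\Delta$. There are only $O(1)$ such primes, so $\Sigma\ll\Sigma'$ at non-exceptional points.

The condition $p^a\mid\Gamma_p(\eta)$ has density at most $10p^{-a/10}$. If $j(\eta)>Z$, then $j(\eta)$ has a divisor in $(Z,Z^2]$. Hence the exceptional points make up a proportion $\lesssim Z^{-1/10}$ of $B$. Split them according to whether $b_*s^{1/2}\ge Z^{1/20}$, and use (19). Their contribution to $\sum\Sigma(\eta)r(\eta)$ is $\lesssim|B|Z^{-1/40}$.

*Step 2: distribution in sublattices.* We show that there is $c_0\in[0,1]$ such that
$$\sum_{\eta\in B\cap\mathfrak t'}\Sigma'(\eta)=|B|\Bigl(\frac{c_0}d+O(Z^{-3})\Bigr)\tag{22}$$
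for every sublattice $\mathfrak t'$ of index $d\le Z^2$ prime to $2\Delta$.

Fix the value $j\le Z$ of $j(\eta)$. By Lemma 9(c) and Hensel's lemma, the factors at $p\mid2j$, together with the condition $\eta\in\mathfrak t'$, are periodic modulo $a=32dj^3$. Their product has mean at most one, so it is at most $a^2$.

The remaining factors are the $\phi_p$. Write each as its mean plus $\phi_p^0$, and expand. The product of the means, summed over $j$, gives the main term. Here $c_0$ is the mass of $\{j(\eta)\le Z\}$ for the product of the probability densities $\sigma_p$.

There are $\lesssim1$ other terms. Each contains a product $\phi_q^0=\prod_{p\mid q}\phi_p^0$, where $q>1$ divides $\Delta$ and is prime to $a$. It suffices to show that the average $\mathcal S$ of $\phi_q^0$ over any class modulo $a$ in $B$ is $\ll\Delta^{-c}$, with $c>0$ independent of $\kappa_0$. Such a class is a box with sides at least $\Delta^{1/14}$.

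Put $Z_0=\Delta^{1/100}$. If $q\le Z_0^2$, periodicity gives $|\mathcal S|\lesssim Z_0^2\Delta^{-1/14}$. Otherwise, since all prime factors of $q$ are at most $Z_0$, we can write
$$q=q_0q_1\cdots q_k,\qquad k\le100,\quad q_0>Z_0,\quad\text{all }q_i\le Z_0^2.$$
For $i=1,\dots,k$ in turn, average over the shifts $aq_i\zeta$ with $\zeta\in[1,q_0]^2$, and apply Cauchy–Schwarz. These shifts fix $\phi^0_{q_i}$, so this removes the factor belonging to $q_i$. The differences of the shifts are uniformly distributed modulo $q_0$. After $k$ steps only $q_0$ remains. The Chinese remainder theorem and Lemma 10 give
$$|\mathcal S|^{2^k}\lesssim q_0^{-1/2}+Z_0^4\Delta^{-1/14}.$$
This proves (22). We now fix $\kappa_0$.

*Step 3: the sieve.* Put $u=c_1\log\ell$ and $z=Z^{1/u}$. Call an ideal of $O_F$ *smooth* if it is prime to $2\Delta$ and all its prime factors have norm at most $z$. Let $\mathfrak m_z$ be the smooth part of $\mathfrak m=\mathfrak m(\eta)$. The complementary part has $O(u)$ prime factors. So, for a small absolute $c_1>0$,
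$$\ell^{-1/2}r(\eta)\le\sum_{\mathfrak e\mid\mathfrak m_z}\chi(\mathfrak e)=\sum_{\mathfrak e\mid\mathfrak m_z,\ N\mathfrak e\le Z}\chi(\mathfrak e)+O\bigl(\mathrm d(\mathfrak m)1_{N\mathfrak m_z>Z}\bigr),\tag{23}$$
where $\mathrm d$ counts divisors. For every fixed $a>0$, Rankin's trick with exponent $a/\log z$ gives
$$\sum_{\mathfrak e\text{ smooth},\ N\mathfrak e>Z}\frac1{N\mathfrak e}\ll_ae^{-au}\ell^2=\ell^{2-ac_1}.\tag{24}$$

Sum (23) over $B$ with weight $\Sigma'$. By (22) and (24), the first term contributes $|B|(c_0\Pi+O(\ell^{-2}))$, where
$$\Pi=\prod_{\mathfrak p\text{ smooth}}\Bigl(1-\frac{\chi(\mathfrak p)}{N\mathfrak p}\Bigr)^{-1}\ll(\log\ell)^4L(1+1/\ell,\chi)$$
by Mertens' estimate.

For the error term, write $\mathfrak m$ as a product of $O(1)$ ideals, each either prime or of norm at most $Z$. This shows that
$$\mathrm d(\mathfrak m)^2\ll\sum_{\mathfrak e\mid\mathfrak m,\ N\mathfrak e\le Z}\mathrm d(\mathfrak e)^{O(1)}.$$
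So (22) gives $\sum_B\Sigma'\,\mathrm d(\mathfrak m)^2\ll|B|\ell^{O(1)}$. If $N\mathfrak m_z>Z$, then $\mathfrak m$ has a smooth divisor with norm in $(Z,Z^2]$. By (22) and (24), these points have total weight $\ll_a|B|\ell^{2-ac_1}$. Taking $a$ large, Cauchy–Schwarz bounds the contribution of the error term by $O(|B|\ell^{-2})$.

Combining this with Step 1, and using $L(1+1/\ell,\chi)\gg\ell^{-2}$, we obtain
$$\sum_{0<|\eta|\le\mathcal V/y}\Sigma(\eta)r(\eta)\ll\mathcal Vy^{-2}\ell^{1/2}(\log\ell)^4L(1+1/\ell,\chi).$$
Now (18) and Proposition 3 give (21).

*Proof of Proposition 8.* We always have $\rho\le\mathcal V$. Integrate (21) up to $Z$, and (20) from $Z$ to $\mathcal V$. For some absolute $c>0$ this gives
$$\operatorname{Av}\rho\ll\int_0^\infty\min\{1,hy^{-2}\}\,dy+h\Delta^{-c}\ll h^{1/2}+h\Delta^{-c}=o(h).\qquad∎$$

## 7. Proofs of the theorems

Computing the Faltings height with the section $\chi_{10}$ gives
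$$10h=\sum_p\delta_p(C)-\operatorname{Av}\log\bigl(|\chi_{10}(\tau)|(\det\operatorname{Im}\tau)^5\bigr)+O(1).\tag{25}$$
The expression inside the logarithm is bounded above, because $\chi_{10}$ is a cusp form. In the other direction, for Siegel reduced $\tau$ one has [HP, §5]
$$|\chi_{10}(\tau)|\gg\min\{1,|\tau_{12}|\}^2\exp(-2\pi\operatorname{tr}\operatorname{Im}\tau).$$
For such $\tau$ we also have $\det\operatorname{Im}\tau\gg1$, and the period $(0,1)$ shows that $\operatorname{tr}\operatorname{Im}\tau\ll\rho$. By Propositions 6 and 8, the archimedean term in (25) is $o(h)$. Together with Propositions 3 and 7, this proves Theorem 2. All constants are effective; in particular, Siegel's lower bound for $L(1,\chi)$ was never used.

Suppose that $C$ has potentially good reduction outside $S$. Theorem 2 gives
$$(10+o(1))h=\sum_{p\in S}\delta_p(C)=o(h).$$
This is impossible once $\Delta$ exceeds an effective bound depending on $S$. There are finitely many quartic orders of bounded discriminant. Each has four CM types and finitely many classes of lattices, and each abelian surface has finitely many principal polarizations up to isomorphism. Torelli's theorem completes the proof of Theorem 1. ∎
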